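\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.95cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\del}{\partial}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}
\title{\bf\Large Global stability of Minkowski spacetime\\ in Horndeski and Lovelock theories}
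\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove small data global existence, pointwise decay and causal geodesic completeness for Horndeski's scalar-tensor theories, including Einstein-scalar-Gauss-Bonnet gravity, and for Lovelock's theories in all dimensions. The scalar field may be massive or massless, and no symmetry is assumed. The data are either hyperboloidal, or asymptotically flat and stationary outside a compact set. The field equations form a fully nonlinear wave--Klein-Gordon system, whose top-order energy inequality contains a term that decays too slowly even to be critical. We control this term by a weighted energy scheme resembling one that Dong and Wyatt developed for semilinear systems in two space dimensions.
\end{abstract}

\section{Introduction}

This paper concerns a Lorentzian metric $g$ and a real function $\phi$ in $1+n$ dimensions, $n\geq3$, which solve
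\begin{equation}\label{eq:field}
E^{\mu\nu}:=G^{\mu\nu}+Q^{\mu\nu}=0,\qquad E_\phi:=-\Box_g\phi+m^2\phi+Q_\phi=0 .
\end{equation}
Here $G^{\mu\nu}$ is the Einstein tensor and $m\geq0$ is a constant. We call the theory \eqref{eq:field} \emph{admissible} if it has two properties.
\begin{itemize}
\item[(A1)] There is a smooth, local, diffeomorphism invariant action whose first variation equals $-\int(E^{\mu\nu}\dot g_{\mu\nu}+E_\phi\dot\phi)\,d\mu_g$.
\item[(A2)] The terms $Q^{\mu\nu},Q_\phi$ are smooth functions of $g$, $\phi$ and
$\mathcal J:=(m\phi,\,d\phi,\,\Hess_g\phi,\,\Rm_g)$, and they vanish to second order at $\mathcal J=0$.
\end{itemize}
The equations are thus of second order, but may be nonlinear in the second derivatives.

The first family of examples, with $n=3$, is due to Horndeski \cite{Horndeski}. With $X=-\frac12g^{-1}(d\phi,d\phi)$ and $\mathsf H=\Hess_g\phi$, it has the Lagrangian \cite{KYY}
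\begin{align*}
&G_2+G_3\tr\mathsf H+G_4R+\del_XG_4\big((\tr\mathsf H)^2-\tr\mathsf H^2\big)+G_5\,G^{\mu\nu}\mathsf H_{\mu\nu}\\
&\qquad-\tfrac16\del_XG_5\big((\tr\mathsf H)^3-3\tr\mathsf H\,\tr\mathsf H^2+2\tr\mathsf H^3\big)
+G_6(\phi)\big(R^2-4|\mathrm{Ric}|^2+|\Rm|^2\big),
\end{align*}
where $G_2,\dots,G_5$ are smooth functions of $(\phi,X)$. We display the Gauss-Bonnet coupling $G_6$ separately, because it corresponds to singular choices of the other functions. Up to a divergence, the terms with at most two derivatives are $F(\phi)R+W(\phi)X-V(\phi)$. Assume that
\begin{equation}\label{eq:healthy}
F(0)>0,\qquad (FW+3F'^2)(0)>0,\qquad\text{and either }V\equiv0\text{ or }V(0)=V'(0)=0<V''(0).
\end{equation}
Replacing $g$ by $F(\phi)g$ and reparametrising $\phi$, we may take $F=W=1$. (Only the values of the $G_i$ near the origin matter.) The remaining terms have at least four derivatives, so they contribute nothing linear in $\mathcal J$ to the field equations. Hence the theory is admissible.

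The second family consists of Lovelock's theories \cite{Lovelock} with zero cosmological constant and nonzero Einstein term, such as Einstein-Gauss-Bonnet gravity for $n\geq4$. For these, $Q^{\mu\nu}$ is a polynomial in the curvature. They fit into \eqref{eq:field} after adding a minimally coupled scalar field with zero data.

These theories are standard models for deviations from general relativity. Their characteristic cones depend on the curvature, so a solution could break down by forming a shock or by losing hyperbolicity. We show that neither happens for small localised perturbations of Minkowski spacetime, in any admissible theory.

\subsection{Previous Work}

\paragraph{General Relativity.}
In vacuum, Friedrich \cite{Friedrich} proved stability for hyperboloidal data, and Christodoulou and Klainerman \cite{CK} for asymptotically flat data. Lindblad and Rodnianski gave proofs in wave coordinates, first for data that are Schwarzschild outside a compact set \cite{LR05}, and then in general and with a massless scalar field \cite{LR10}. Higher dimensions are treated in \cite{CCL}. The Einstein-Klein-Gordon system was settled by LeFloch and Ma \cite{LM} and Q.~Wang \cite{QWang} with a Schwarzschild exterior, and by Ionescu and Pausader \cite{IP} and LeFloch and Ma \cite{LM2} without it. The latter authors also study $f(R)$ gravity \cite{LM3}. We refer to \cite{Shen} for a recent survey. In all of these problems the characteristics are the null cones of the metric.

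\paragraph{Horndeski and Lovelock Theories.}
Here even the local theory is recent. Papallo and Reall \cite{PR} showed that the equations in harmonic gauge generally fail to be strongly hyperbolic, however weak the fields. Kov\'acs and Reall \cite{KR} then obtained local well-posedness for weak fields in a modified harmonic gauge, which uses two auxiliary metrics. Reall, Tanahashi and Way \cite{RTW} argued that shocks form in Lovelock theories, and discussed the stability of Minkowski spacetime heuristically. Loss of hyperbolicity has been observed numerically for stronger data \cite{RP}. We know of no earlier global stability theorem for Minkowski spacetime in Einstein-scalar-Gauss-Bonnet gravity, in Lovelock theories other than Einstein's, or in the general Horndeski class.

\paragraph{Below-Critical Wave--Klein-Gordon Systems.}
Call an inequality $\cE'\lesssim s^{-p}\cE$ \emph{critical} if $p=1$ and \emph{below-critical} if $p<1$. Dong and Wyatt \cite{DW} proved global existence for two semilinear systems in two space dimensions that contain a below-critical term. They let the top-order Klein-Gordon energy grow by a full power of time and measure the wave component in a weighted energy. The deficit in one equation is then matched by a surplus in the other. This requires sharp pointwise bounds, which they recover at lower order through transformations that lose derivatives. Our scheme for \eqref{eq:field} is in the same spirit. Related hierarchies of energies appear in \cite{LM,HSW}.

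\subsection{Main Statements and Difficulties}

An \emph{initial data set} $(\bar g,\kappa,\phi_0,\phi_1)$ consists of the induced metric, the second fundamental form, and the values of $\phi$ and its normal derivative. We always require it to be smooth and to satisfy the constraints of Section \ref{sec:var}. Inside the future light cone the Minkowski metric is
\[
\eta=-ds^2+s^2\gamma,\qquad s=\sqrt{t^2-r^2},
\]
where $(\HH^n,\gamma)$ is hyperbolic space. Let $D$ be the connection of $\eta$. We measure tensors with $ds^2+s^2\gamma$, and write $\ell=1+\log s$. Our first result concerns data on the hyperboloid $\{s=1\}$.

\begin{theorem}\label{thm1}
For every admissible theory there are an integer $N_0$ and constants $\eps_0,C>0$ with the following property. If an initial data set on $\HH^n$ satisfies
\begin{equation}\label{eq:small}
\|\bar g-\gamma\|_{H^{N_0+1}}+\|\kappa-\gamma\|_{H^{N_0}}+\|\phi_0\|_{H^{N_0+1}}+\|\phi_1\|_{H^{N_0}}\leq\eps\leq\eps_0,
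\end{equation}
then it is induced on $\{s=1\}$ by a smooth solution of \eqref{eq:field} on $[1,\infty)\times\HH^n$. This solution is future causally geodesically complete, and
\begin{equation}\label{eq:decay}
\begin{gathered}
|g-\eta|+s|Dg|+s^2|\Rm_g|\leq C\eps s^{-1}\ell^{12},\\
|\phi|\leq C\eps s^{-3/2}\ \text{ if }m>0,\qquad |\phi|\leq C\eps s^{-1}\ell^{12}\ \text{ if }m=0 .
\end{gathered}
\end{equation}
\end{theorem}

The hardest case is $n=3$, $m>0$. Put $h=g-\eta$, and let $\nabla$ be the connection of $\gamma$, which plays the role of the Lorentz boosts. The equations contain the products $\del^2h\,\del^2\phi$ and $\del^2h\,\del^2h$. At top order we must therefore estimate $h$ and $\phi$ together, in one energy $\cE_1$. This energy controls the top-order term $\nabla^{k}h$ only with the loss of a factor $s$. Since $\del^2\phi$ decays no faster than $s^{-3/2}$, commutation gives at best
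\[
\|\nabla^{k}h\;\del^2\phi\|_{L^2}\lesssim\eps s^{-1/2}\cE_1,
\]
which is below-critical. A second difficulty is that $\cE_1$ comes from a pseudodifferential symmetriser. Even for the linear problem, the resulting estimate allows growth like $s^a$, where $a$ need not be small.

\paragraph{Novelties in the Proof.}
Let $\cE_0$ be the energy of $h$ alone, one order lower. At that order the fully nonlinear terms are merely sources. Schematically, the couplings are
\[
\cE_1'\lesssim\eps s^{-1/2}\cE_0,\qquad \cE_0'\lesssim\eps s^{-3/2}\cE_1 ,
\]
so $\cE_1+s^{1/2}\cE_0$ obeys a critical inequality. This resembles the balance found in \cite{DW}, with a power of $s$ in place of their power of $t-r$. It also deals with the second difficulty, because it tolerates polynomial growth. We arrange for the growth rate to be independent of the number of derivatives. Interpolation then makes the loss at low orders as small as we wish, a device taken from Rodnianski and Speck \cite{RS}.

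At low orders we can afford to lose derivatives. The sharp decay of $\phi$ follows from an ordinary differential equation along rays, as in Klainerman \cite{Klainerman}. The source that $\phi$ creates for $h$ splits into an almost conserved density and a total derivative. The total derivative is harmless, as it is in the second model of \cite{DW}.

Finally, we build the auxiliary metrics of \cite{KR} from $\del_s$ rather than $\del_t$. The reduced system then has three propagation speeds but remains Lorentz invariant. One lower-order term in the gauge condition, in the spirit of \cite{Ringstrom}, makes the gauge modes decay. We work in unweighted Sobolev spaces on $\HH^n$, as Wang and Yuan \cite{WY} do for the Einstein-scalar field system, and never need to identify null forms.

\medskip
Our second result concerns asymptotically flat data. Let
\[
g_M=-f\,dt^2+f^{-1}dr^2+r^2d\Omega^2,\qquad f=1-2Mr^{2-n},
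\]
be the Schwarzschild metric. It need not solve \eqref{eq:field}, so we allow corrections to it. Fix $R>0$. An \emph{end of size $\eps$ and order $k$} is a smooth, $t$-independent solution $(g_e,\phi_e)$ on $\{r\geq R/2\}$ such that, in Cartesian coordinates and for some $M$,
\[
|M|+r^{n+1+|I|}|\del^I(g_e-g_M)|+r^{n-1+|I|}|\del^I\phi_e|\leq\eps,\qquad|I|\leq k.
\]

\begin{theorem}\label{thm2}
For every admissible theory and every $R>0$ there are an integer $N_1$ and constants $\eps_1,C>0$ with the following property. Let an initial data set on $\RR^n$ agree for $r\geq R$ with the data induced on $\{t=0\}$ by an end of size $\eps\leq\eps_1$ and order $N_1+2$. Suppose that on $\{r<2R\}$
\[
\|\bar g_{ij}-\delta_{ij}\|_{H^{N_1+1}}+\|\kappa\|_{H^{N_1}}+\|\phi_0\|_{H^{N_1+1}}+\|\phi_1\|_{H^{N_1}}\leq\eps .
\]
Then the data have a smooth, globally hyperbolic, causally geodesically complete development solving \eqref{eq:field}. It consists of a compact set on which it is $C\eps$-close to Minkowski spacetime, a region in which it equals the end, and a future and a past region in which \eqref{eq:decay} holds.
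\end{theorem}

\paragraph{Scope of the Results.}
Proposition \ref{prop:data} shows that every admissible theory has ends of all small masses, and an infinite-dimensional family of data satisfying the hypotheses of Theorem \ref{thm2}. We do not treat data with general tails at spatial infinity. For $m=0$ our hypotheses exclude a potential and a nonzero scalar charge. The rate $s^{-3/2}$ is the linear one when $n=3$. We have not optimised the logarithms, nor the rates for $n\geq4$.

\paragraph{Outline.}
Section \ref{sec:prelim} fixes the notation and the gauge. Section \ref{sec:tools} contains the linear estimates and the local theory. Theorem \ref{thm1} is proved in Section \ref{sec:global}, and Theorem \ref{thm2} in Section \ref{sec:flat}.

\section{Preliminaries}\label{sec:prelim}

Let $(\mathsf e_i)$ be a local orthonormal frame of $\gamma$, and put $e_0=\del_s$, $e_i=s^{-1}\mathsf e_i$. We identify a spacetime tensor with its components in this frame. These form a collection of $s$-dependent tensors on $\HH^n$, on which $\nabla$ and $\Delta=\nabla^i\nabla_i$ act. With $\tau=\log s$ and $\Box=\eta^{\alpha\beta}D_\alpha D_\beta$, we have
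\begin{equation}\label{eq:D}
D_0=\del_s,\qquad D_i=s^{-1}(\nabla_i+B_i),\qquad
s^2\Box=-\del_\tau^2-(n-1)\del_\tau+\sum_i(\nabla_i+B_i)^2 .
\end{equation}
Here $B_i$ is the derivation given on one-forms by $(B_i\omega)_0=-\omega_i$ and $(B_i\omega)_j=-\delta_{ij}\omega_0$. We set
\begin{align*}
\del u&=(\del_su,\ s^{-1}\nabla u),&\dd u&=(\del u,\ s^{-1}u),\\
\del^2u&=(\del_s^2u,\ s^{-1}\nabla\del_su,\ s^{-2}\nabla^2_{\rm sym}u),&\dd^2u&=(\del^2u,\ s^{-1}\dd u).
\end{align*}
Then $Du$ is a fixed linear function of $\dd u$, and $D^2u-\del^2u$ is a fixed linear function of $s^{-1}\dd u$.

\paragraph{Standard notation.}
Greek indices run from $0$ to $n$ and Roman indices from $1$ to $n$. Repeated indices are summed. Unless stated otherwise, $L^p$ and $H^k$ norms are taken over $(\HH^n,\gamma)$ at fixed $s$. The space $H^n$ is an algebra and embeds in $C^1$. Constants implicit in $\lesssim$ may depend on the theory and on the number of derivatives, but not on $s$.

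\subsection{Variational structure}\label{sec:var}

The unknown $\Phi=(h,\phi)$ takes values in $\cV=S^2T^*\oplus\RR$. Let $\Pi$ be the projection onto the scalar part. Diffeomorphism invariance gives the identity
\begin{equation}\label{eq:noether}
2(\dv_gE)^\nu=E_\phi\,g^{\nu\mu}\del_\mu\phi .
\end{equation}
For covectors $\xi,\omega$ put $d(\xi)\omega=(\xi\otimes\omega+\omega\otimes\xi,0)\in\cV$. Let $\mathscr P$ be the vector space of real symbols $P(\xi)=P^{\alpha\beta}\xi_\alpha\xi_\beta:\cV\to\cV^*$ such that
\[
P(\xi)^\top=P(\xi),\qquad P(\xi)d(\xi)=0\qquad\text{for all }\xi .
\]
At any $(g,\phi)$, whether or not it is a solution, the principal symbol of the linearisation of $E$ belongs to $\mathscr P$. It is symmetric because it comes from a second variation. It annihilates $d(\xi)$ because $\del^2g$ enters only through the curvature. For the operator $(G^{\mu\nu},-\Box_g\phi)$ the symbol is the quadratic form
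\begin{equation}\label{eq:Pg}
P_g(\xi):(u,\varphi)\mapsto-|\xi|_g^2\big(\tfrac12u^{\mu\nu}\bar u_{\mu\nu}+\varphi^2\big)+|\xi^\mu\bar u_{\mu\,\cdot}|_g^2,\qquad\bar u=u-\tfrac12(\tr_gu)g .
\end{equation}

Since $d(\xi)^\top P(\xi)=0$, the vector $E^{\mu\nu}\xi_\mu$ contains no second derivatives transverse to a hypersurface with conormal $\xi$. In Gaussian coordinates it is therefore a function of the data alone. Its vanishing is what we mean by the \emph{constraints}.

\subsection{The reduced equations}

For a timelike vector $T$ define the inverse metrics
\begin{equation}\label{eq:aux}
\tilde\eta^{\alpha\beta}=\eta^{\alpha\beta}-2T^\alpha T^\beta,\qquad\hat\eta^{\alpha\beta}=\eta^{\alpha\beta}-T^\alpha T^\beta .
\end{equation}
Unless stated otherwise, $T=\del_s$. Our gauge condition is the linear equation $H(h)=0$, where
\begin{equation}\label{eq:H}
H(h)_\mu=\tilde\eta^{\alpha\beta}\big(D_\alpha h_{\beta\mu}-\tfrac12D_\mu h_{\alpha\beta}\big)+s^{-1}h_{ii}\,(ds)_\mu .
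\end{equation}
We raise the index of $H$ with $\eta$ and consider the reduced equations
\begin{equation}\label{eq:red}
E^{\mu\nu}=\hat\eta^{\beta(\mu}D_\beta H^{\nu)}-\tfrac12\hat\eta^{\mu\nu}D_\beta H^\beta,\qquad E_\phi=0 .
\end{equation}
Let $\tilde\beta(\xi)(u,\varphi)_\mu=\tilde\eta^{\alpha\beta}(\xi_\alpha u_{\beta\mu}-\frac12\xi_\mu u_{\alpha\beta})$, and define $\hat\beta$ in the same way from $\hat\eta$. The principal symbol of the linearisation of \eqref{eq:red} is
\begin{equation}\label{eq:symbol}
\cP=\cP_g+P_1,\qquad\cP_g:=P_g-\hat\beta^\top\eta^{-1}\tilde\beta,\qquad P_1\in\mathscr P .
\end{equation}

Define the \emph{wave component} $w$ to be $h$ if $m>0$, and $(h,\phi)$ if $m=0$. Put
\[
J'=(m\phi,\ \dd\Phi),\qquad J=(J',\ \del^2\Phi).
\]
We always assume that $|w|+|J|$ is small. Until the end of Section \ref{sec:global}, $O(u)$ denotes a linear function of $u$ whose coefficients are smooth functions of $(w,J,s^{-1})$, equivariant under rotations of the frame. Similarly, $O(uv)$ denotes a bilinear function.

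By (A2) and Taylor's formula, \eqref{eq:red} takes the form
\begin{equation}\label{eq:main}
\cP_g^{\alpha\beta}\del^2_{\alpha\beta}\Phi+m^2\Pi\Phi+s^{-1}c(h)\dd\Phi+\mathcal Q(w,J,s^{-1})=0,\qquad\mathcal Q=O(J^2).
\end{equation}
The coefficients $\cP_g$ and $c(h)$ do not mix the two components of $\Phi$, and $P_1=\del\mathcal Q/\del(\del^2\Phi)=O(J)$. In particular
\begin{equation}\label{eq:wave}
\cP_g^{\alpha\beta}\del^2_{\alpha\beta}w+s^{-1}c(h)\dd w=O(J^2).
\end{equation}
The matrix $\cP_g^{00}$ is invertible by Lemma \ref{lem:sym} below. Solving \eqref{eq:main} and \eqref{eq:wave} for the second time derivatives gives
\begin{equation}\label{eq:solve}
J=O(J')+s^{-1}O(\nabla J'),\qquad\dd^2w=s^{-1}O(\dd w)+s^{-1}O(\nabla\dd w)+O(J^2).
\end{equation}

\section{Auxiliary tools}\label{sec:tools}

\subsection{The symmetriser}

The next lemma is due to Kov\'acs and Reall \cite{KR}. We include a proof because we need its last assertion, which controls the mass term.

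We work at one point, in coordinates for which $dx^0$ and $\del_{x^0}$ are $\eta$-timelike, and regard $\eta,T,g,P_1$ as parameters. For $\xi=(\lambda,\zeta)$ with $|\zeta|=1$, write \eqref{eq:symbol} as $\cP(\xi)=A_2\lambda^2+A_1\lambda+A_0$, and put
\[
\cM=\begin{pmatrix}0&I\\-A_2^{-1}A_0&-A_2^{-1}A_1\end{pmatrix}\qquad\text{on }\cV\oplus\cV .
\]

\begin{lemma}\label{lem:sym}
Let $g-\eta$ and $P_1$ be small, with a threshold that is locally uniform in $(\eta,T)$. Then $A_2$ is invertible, and there is a symmetric positive definite matrix $\cK$, smooth in $(\eta,T,g,P_1,\zeta)$, such that $\cK\cM$ is symmetric. If $P_1=0$, the row and column of $\cK$ belonging to the scalar part of the second copy of $\cV$ vanish, except for the diagonal entry $-g^{00}$.
\end{lemma}

\begin{proof}
Put $P=P_g+P_1$. Since $\tilde\beta d=\tilde\eta(\xi,\xi)I$ and $\hat\beta d=\hat\eta(\xi,\xi)I$, we have
\begin{equation}\label{eq:ids}
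\cP d=-\tilde\eta(\xi,\xi)\,\hat\beta^\top\eta^{-1},\qquad d^\top\cP=-\hat\eta(\xi,\xi)\,\eta^{-1}\tilde\beta .
\end{equation}
So $\dim\ker\cP(\xi)\geq n+1$ whenever $\xi$ is null for $\tilde\eta$ or $\hat\eta$. The three null cones meet only at the origin, and $dx^0$ is timelike for each metric. They therefore give six distinct real roots $\lambda$.

First let $g=\eta$ and $P_1=0$. Suppose that $\xi$ lies on none of the cones and $\cP(\xi)v=0$. Then \eqref{eq:ids} gives $\tilde\beta v=0$, hence $Pv=0$. Subtracting from $v$ a term $d\omega$ so that $\xi^\mu\bar u_{\mu\nu}=0$, we see from \eqref{eq:Pg} that $v=d\omega$. Then $\tilde\beta v=0$ forces $v=0$. In particular $A_2=\cP(dx^0)$ is invertible.

Let $\cV_0$ consist of the pairs $(u,\varphi)$ with $u$ trace-free and transverse to both $dx^0$ and $\zeta$. It has dimension $p=n(n-1)/2$ and meets the range of $d$ trivially. If $\xi$ is $\eta$-null, then $\cV_0\subset\ker P$, and every $v_0\in\cV_0$ has a unique correction $v_0+d\omega$ in $\ker\tilde\beta$. Hence $\dim\ker\cP\geq p$. Since $2(n+1)+p=\dim\cV$, the matrix $\cM$ is diagonalisable, and all these lower bounds are the exact multiplicities.

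For nearby parameters the spectrum splits into six clusters, with smooth real spectral projections. By \eqref{eq:ids}, each of the four clusters coming from $\tilde\eta$ and $\hat\eta$ is still a single semisimple real eigenvalue. Call their projections $\pi_1,\dots,\pi_4$, and call the other two $\pi_\pm$. Write $P=A_2'\lambda^2+A_1'\lambda+A_0'$, let $\lambda_-<0<\lambda_+$ be the roots of $|\xi|^2_g$, and define
\[
\Omega=\begin{pmatrix}A_1'&A_2'\\A_2'&0\end{pmatrix},\qquad
\cK=\sum_{j=1}^4\pi_j^\top\pi_j+\sum_\pm\lambda_\pm\,\pi_\pm^\top\Omega\,\pi_\pm .
\]

Let $y=(y_1,y_2)$ lie in the range of $\pi_\pm$. The first component $v(\sigma)$ of $e^{\sigma\cM}y$ solves $\cP(\del_\sigma,\zeta)v=0$. It is an exponential polynomial, none of whose exponents is a root of $\hat\eta(\xi,\xi)$. So \eqref{eq:ids} gives $\tilde\beta(\del_\sigma,\zeta)v=0$, and then $P(\del_\sigma,\zeta)v=0$. At $\sigma=0$ this says
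\[
\Omega\cM y=(-A_0'y_1,\ A_2'y_2).
\]
As $A_0'$ and $A_2'$ are symmetric, so is $\cK\cM$.

It suffices to check positivity at $g=\eta$, $P_1=0$. There $y=(v,\lambda_\pm v)$ with $v=v_0+d\omega$ and $v_0=(u,\varphi)\in\cV_0$, and $y^\top\Omega y=v^\top(\del_\lambda P)v$. Differentiating $Pd=0$ shows that $(\del_\lambda P)d\omega$ is orthogonal to $\ker P$. Hence
\[
\lambda_\pm\,y^\top\Omega y=\lambda_\pm v_0^\top(\del_\lambda P)v_0=-\eta^{00}\lambda_\pm(\lambda_\pm-\lambda_\mp)\big(\tfrac12|u|_\eta^2+\varphi^2\big),
\]
which is positive for $y\neq0$.

Finally, if $P_1=0$ then none of the matrices mixes tensor and scalar parts. Write a scalar pair as $y=\sum_\pm\varphi_\pm(1,\lambda_\pm)$. Then
\[
y^\top\cK y=-g^{00}\sum_\pm\lambda_\pm(\lambda_\pm-\lambda_\mp)\varphi_\pm^2=-g^{00}\big(y_2^2-\lambda_+\lambda_-y_1^2\big).\qedhere
\]
\end{proof}

\subsection{Energy estimates}

We use Calder\'on's calculus \cite{Calderon}; see also \cite[Chapter 4]{Taylor}. Let $p(x,\zeta)$ and $q(x,\zeta)$ be matrix symbols on $\RR^n$, homogeneous of degree zero in $\zeta$, whose $\zeta$-derivatives on the unit sphere are bounded and Lipschitz in $x$. Let $\Lambda$ be the multiplier $|\zeta|$. Then $\Op(p)$ is bounded on $L^2$, in terms of the suprema of finitely many of these derivatives. The operators
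\begin{equation}\label{eq:calderon}
[\Op(p),\Lambda],\qquad\big(\Op(p)\Op(q)-\Op(pq)\big)\Lambda,\qquad\big(\Op(p)^*-\Op(p^*)\big)\Lambda
\end{equation}
are bounded on $L^2$, in terms of the corresponding Lipschitz norms.

For a section $U$ of $\cV$ or of $T^*\HH^n\otimes\cV$, define
\[
\bP U=(\cP_g+P_1)^{\alpha\beta}\del^2_{\alpha\beta}U+m^2\Pi U+s^{-1}c(h)\dd U,\qquad\|U\|_E=\|\dd U\|_{L^2}+m\|\Pi U\|_{L^2}.
\]

\begin{proposition}\label{prop:energy}
There are constants $c_0,a,C>0$ with the following property. Suppose that $h$ and a $\mathscr P$-valued field $P_1$ satisfy
\begin{equation}\label{eq:coef}
|h|+|P_1|\leq c_0,\qquad s|\del h|+s|\del P_1|+ms|P_1|\leq1 .
\end{equation}
Then every $U\in C^0H^2\cap C^1H^1\cap C^2L^2$ obeys
\[
\|U(s)\|_E\leq Cs^a\|U(1)\|_E+C\int_1^s(s/s')^a\,\|\bP U(s')\|_{L^2}\,ds'.
\]
\end{proposition}

\begin{proof}
By iteration it is enough to prove, with a constant independent of $S\geq1$, that
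\begin{equation}\label{eq:dyadic}
\|U(s)\|_E\lesssim\|U(S)\|_E+\int_S^s\|\bP U\|_{L^2}\,ds',\qquad S\leq s\leq2S .
\end{equation}
Put $x^0=s/S$ and multiply the equation by $S^2$. The background geometry becomes independent of $S$, and the mass becomes $mS$. By \eqref{eq:coef} the coefficients are uniformly Lipschitz.

Divide $[1,2]$ into a fixed number of short intervals. Take a uniformly locally finite partition of unity $(\chi_j)$ on $\HH^n$, subordinate to small normal coordinate balls. On each resulting cell, $(\eta,T,g,P_1)$ is close to a constant value $(\eta_0,T_0,\eta_0,0)$ from a compact family. We extend it to all $x\in\RR^n$ by cutting off its difference from that value. In coordinate components, $U_j=\chi_jU$ solves
\[
\cP^{\alpha\beta}\del_{x^\alpha}\del_{x^\beta}U_j+m^2S^2\Pi U_j=F_j,\qquad
\sum_j\|F_j\|_{L^2}^2\lesssim S^4\|\bP U\|_{L^2}^2+S^2\|U\|_E^2 .
\]
An additional index in $T^*\HH^n$ is treated componentwise. For $Y=(i\Lambda U_j,\del_{x^0}U_j)$ the equation reads
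\[
\del_{x^0}Y=i\Op(\cM)\Lambda Y+\big(0,\ A_2^{-1}(F_j-m^2S^2\Pi U_j)\big).
\]

Let $\mathbf K$ be the self-adjoint part of $\Op(\cK)$. It is positive, since $\cK$ is uniformly close to a positive symbol independent of $x$. Put
\[
\mathsf E_j=\langle\mathbf KY,Y\rangle+m^2S^2\|\Pi U_j\|_{L^2}^2+\|U_j\|_{L^2}^2,\qquad\text{so that}\quad\sum_j\mathsf E_j\simeq S^2\|U\|_E^2 .
\]
By \eqref{eq:calderon}, $\mathbf K\Op(\cM)\Lambda$ is self-adjoint up to a bounded operator. The operator $\del_{x^0}\mathbf K$ is bounded. The mass contributes to $\del_{x^0}\mathsf E_j$ the quantity
\[
2m^2S^2\Big(\langle\Pi U_j,\del_{x^0}U_j\rangle-\operatorname{Re}\big\langle\mathbf KY,(0,A_2^{-1}\Pi U_j)\big\rangle\Big).
\]
By the last assertion of Lemma \ref{lem:sym}, this vanishes if $P_1$ is replaced by zero in $\mathbf K$ and $A_2$. It is therefore bounded by
\[
Cm^2S^2\|P_1\|_{L^\infty}\|\Pi U_j\|_{L^2}\|Y\|_{L^2}\lesssim\mathsf E_j .
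\]
Thus $\del_{x^0}\mathsf E_j\lesssim\mathsf E_j+\mathsf E_j^{1/2}\|F_j\|_{L^2}$. Summing over $j$ and applying Gr\"onwall's inequality gives \eqref{eq:dyadic}.
\end{proof}

\subsection{Local theory}\label{sec:local}

On a bounded time interval, the preceding proof also applies with arbitrary bounded lower-order terms, with $T=\del_t$, and with a foliation by uniformly spacelike graphs.

This gives finite speed of propagation. Since $\mathscr P$ is a vector space, the difference of two small solutions solves a linear system with a symbol of the form \eqref{eq:symbol}. Suppose that its Cauchy data vanish on a ball. Extend it by zero to the past, and take a spacelike graph which rises above the initial slice only over that ball. The energy estimate on the past translates of the graph shows that the difference vanishes below it. In Minkowski coordinates, graphs of slope $0.99$ are allowed once the solutions are small enough.

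By Lemma \ref{lem:sym}, the theory of symmetrisable hyperbolic systems \cite[Chapter 5]{Taylor} applies to \eqref{eq:red}, as in \cite{KR}. We use it in the following form. Let $k\geq n+4$, and consider smooth Cauchy data in $H^{k+1}\times H^k$ for which $|w|+|J|$ is below a fixed small constant. Here $\del_s^2\Phi$ is the unique small root of \eqref{eq:main}. Such data launch a unique smooth solution in $C^0H^{k+1}\cap C^1H^k$. Its lifespan is bounded below in terms of the $H^{n+5}\times H^{n+4}$ norm, uniformly for bounded initial times. On a prescribed bounded time interval, sufficiently small data and sources give a solution bounded by a constant times their size.

To pass from closed manifolds to $\HH^n$, cut off the data to balls that embed in a fixed closed hyperbolic manifold, and patch the solutions by finite speed of propagation. The same argument with a torus applies to $\RR^n$.

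\begin{lemma}\label{lem:gauge}
An initial data set satisfying \eqref{eq:small} determines Cauchy data for \eqref{eq:red} of size $\lesssim\eps$ in $H^{N_0+1}\times H^{N_0}$. The resulting solution satisfies $H(h)=0$ and \eqref{eq:field}.
\end{lemma}

\begin{proof}
At $s=1$ take unit lapse and zero shift. Then $\kappa$ determines $\del_sh_{ij}$. The terms $\del_sh_{00}$ and $\del_sh_{0j}$ appear in $H_0$ and $H_j$ with coefficients $-\frac32$ and $-3$, and we choose them so that $H=0$. The constraints and the $0\nu$ components of \eqref{eq:red} then give $\del_sH=0$ at $s=1$. By \eqref{eq:noether}, the $g$-divergence of \eqref{eq:red} is a linear homogeneous system for $H$ with principal part $\frac12\hat\eta^{\alpha\beta}\del_\alpha\del_\beta H$. Hence $H\equiv0$.
\end{proof}

\subsection{Product estimates}

Given $0\leq\delta\leq1$, put
\[
Z=s^{-\delta}\nabla,\qquad\|u\|_k=\sum_{j\leq k}\|Z^ju\|_{L^2}.
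\]
The factor $s^{-\delta}$ will absorb the logarithmic loss in the decay of $\nabla h$. Let $\Gamma_{2j}=\Delta^j$ and $\Gamma_{2j+1}=\nabla\Delta^j$.

\begin{lemma}\label{lem:prod}
For $i+j\leq k$ we have, uniformly in $s\geq1$,
\begin{align}
\big\||Z^iu|\,|Z^jv|\big\|_{L^2}&\lesssim\|u\|_{L^\infty}\|v\|_k+\|v\|_{L^\infty}\|u\|_k,\label{eq:GN}\\
\|O(u)\|_k&\lesssim\|u\|_k+\|u\|_{L^\infty}\|(w,J)\|_k,\label{eq:moser}\\
\|u\|_k&\simeq\sum_{j\leq k}s^{-j\delta}\|\Gamma_ju\|_{L^2}.\label{eq:ell}
\end{align}
\end{lemma}

\begin{proof}
These are the Gagliardo-Nirenberg, Moser and elliptic estimates on $(\HH^n,s^{2\delta}\gamma)$. These manifolds have uniformly bounded geometry. None of the inequalities changes when the measure is multiplied by a constant.
\end{proof}

\subsection{Decay estimates}

We need three lower bounds on $\HH^n$:
\begin{equation}\label{eq:spec}
-\Delta\geq n-2\ \text{ on functions},\qquad-\Delta\geq n-1\ \text{ on one-forms},\qquad-\Delta\geq n\ \text{ on }S^2_0,
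\end{equation}
where $S^2_0$ denotes the trace-free symmetric two-tensors. The first follows from the classical bound $-\Delta\geq(n-1)^2/4$, and the second from Bochner's formula. For the third, commuting derivatives gives
\[
\|\nabla u\|_{L^2}^2\geq\int\nabla_iu_{jk}\nabla_ju_{ik}=\|\nabla^iu_{i\,\cdot}\|_{L^2}^2+n\|u\|_{L^2}^2 .
\]

\begin{lemma}\label{lem:osc}
Let $\mu\geq0$, and let $\mathcal A=c_1(-\Delta+c_2)\geq0$, where $c_1>0$ and $c_2$ are constants. If
\[
\del_\tau^2U+\mu\del_\tau U+\mathcal AU=F_1+\del_\tau F_2,
\]
then
\[
\|(U,\del_\tau U)(\tau)\|_{H^{k+1}\times H^k}\lesssim(1+\tau)^2\Big(\|(U,\del_\tau U)(0)\|_{H^{k+1}\times H^k}+\sup_{[0,\tau]}\big(\|F_1\|_{H^k}+\|F_2\|_{H^{k+1}}\big)\Big).
\]
\end{lemma}

\begin{proof}
After applying $(1+\mathcal A)^{k/2}$ we may take $k=0$. With $V=\del_\tau U-F_2$,
\[
\frac d{d\tau}\big(\|V\|_{L^2}^2+\|\mathcal A^{1/2}U\|_{L^2}^2\big)^{1/2}\leq\|F_1-\mu F_2\|_{L^2}+\|\mathcal A^{1/2}F_2\|_{L^2}.
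\]
Integrate this, and then integrate $\del_\tau U=V+F_2$.
\end{proof}

Let $G'$ be the linearisation of the Einstein tensor at $\eta$.

\begin{proposition}\label{prop:decay}
Let $h\in C^0H^{n+5}\cap C^1H^{n+4}$ be smooth and satisfy $H(h)=0$ and $s^3G'(h)=F_1+\del_\tau F_2$. Then
\[
s^2\|\dd h(s)\|_{H^n}\lesssim\ell^{12}\mathcal D,\qquad\mathcal D:=\|\dd h(1)\|_{H^{n+1}}+\sup_{[1,s]}\|(F_1,F_2)\|_{H^{n+2}} .
\]
The same estimate holds for a function $\phi$ with $s^3\Box\phi=F_1+\del_\tau F_2$.
\end{proposition}

\begin{proof}
We first pass to the linearised harmonic gauge, and then estimate the gauge transformation. Traces and divergences are taken with $\eta$.

Solve $\Box\omega=\dv\bar h$ with zero Cauchy data at $s=1$, and put $\pi_{\mu\nu}=D_\mu\omega_\nu+D_\nu\omega_\mu$. Let $u$ be the trace reversal of $h-\pi$. Then
\[
\dv u=0,\qquad-\tfrac12\Box u=G'(h),\qquad\|\dd u(1)\|_{H^{n+1}}\lesssim\mathcal D .
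\]
With $L=-\del_\tau^2-(n-1)\del_\tau+\Delta$, formula \eqref{eq:D} gives
\begin{align*}
s^2(\Box u)_{00}&=Lu_{00}-4\nabla^iu_{0i}+2u_{ii}+2nu_{00},\\
s^2(\Box u)_{0j}&=Lu_{0j}-2\nabla^iu_{ij}-2\nabla_ju_{00}+(n+3)u_{0j},\\
s^2(\Box u)_{jk}&=Lu_{jk}-2\nabla_ju_{0k}-2\nabla_ku_{0j}+2u_{jk}+2\delta_{jk}u_{00}.
\end{align*}
The condition $\dv u=0$ reads
\[
\nabla^iu_{0i}=\del_\tau u_{00}+u_{ii}+nu_{00},\qquad\nabla^iu_{ij}=\del_\tau u_{0j}+(n+1)u_{0j}.
\]
Let $(\cdot)^\circ$ denote the trace-free symmetric spatial part. Set $U_0=s\tr u$, $U_1=su_{00}$, $U_2=(su_{0j})_j$, $U_3=su^\circ$ and $\mathsf F=-s^3\Box u$. Substituting the divergence relations, we obtain the triangular system
\begin{align*}
\big(\del_\tau^2+(n-3)\del_\tau-\Delta-(n-2)\big)U_0&=\tr\mathsf F,\\
\big(\del_\tau^2+(n+1)\del_\tau-\Delta+n\big)U_1&=\mathsf F_{00}-2U_0,\\
\big(\del_\tau^2+(n-1)\del_\tau-\Delta-1\big)U_2&=\mathsf F_{0\,\cdot}-2\nabla U_1,\\
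\big(\del_\tau^2+(n-3)\del_\tau-\Delta-n\big)U_3&=\mathsf F^\circ-4(\nabla U_2)^\circ .
\end{align*}
By \eqref{eq:spec}, Lemma \ref{lem:osc} applies to each equation in turn, with $k=n+1$. Hence
\begin{equation}\label{eq:ubound}
s^2\|\dd(h-\pi)\|_{H^{n+1}}\lesssim\ell^8\mathcal D .
\end{equation}
The first equation alone gives the assertion about $\phi$.

Next, $H(\pi)=\Box\omega-2\del_s^2\omega+s^{-1}\pi_{ii}\,ds$. From \eqref{eq:D},
\[
s^2(\Box\omega)_0=L\omega_0-2\nabla^i\omega_i+n\omega_0,\qquad
s^2(\Box\omega)_j=L\omega_j-2\nabla_j\omega_0+\omega_j,\qquad
s\pi_{ii}=2\nabla^i\omega_i-2n\omega_0 .
\]
The last term in \eqref{eq:H} thus cancels $\nabla^i\omega_i$, and we are left with
\begin{align*}
\big(3\del_\tau^2+(n-3)\del_\tau-\Delta+n\big)\omega_0&=-s^2H(\pi)_0,\\
\big(3\del_\tau^2+(n-3)\del_\tau-\Delta-1\big)\omega_j&=-s^2H(\pi)_j-2\nabla_j\omega_0 .
\end{align*}
Since $H(\pi)=-H(h-\pi)$, the estimate \eqref{eq:ubound} and Lemma \ref{lem:osc} bound $(\omega,\del_\tau\omega)$ in $H^{n+2}\times H^{n+1}$ by $C\ell^{12}\mathcal D$. The equations give the same bound for $\del_\tau^2\omega$ in $H^n$. So $s^2\|\dd\pi\|_{H^n}\lesssim\ell^{12}\mathcal D$. Together with \eqref{eq:ubound}, this proves the claim.
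\end{proof}

\section{Global Existence}\label{sec:global}

\subsection{The bootstraps and preliminary estimates}

Let $a$ be the exponent in Proposition \ref{prop:energy}. Fix an integer $N\geq12\big(1+(n+4)(a+4)\big)$, and set
\[
N_0=N+2,\qquad\delta=\frac1N,\qquad\vartheta=\frac{n+4}N,\qquad\nu=\frac1{12}.
\]
Let $\Phi$ be the local solution from Lemma \ref{lem:gauge}. Our weighted top-order energy is
\[
\cE(s)=\|J'\|_{N+1}+s^{1/2}\|\dd w\|_N .
\]
For constants $1\ll C_1\ll C_2$ to be chosen, let $[1,s^*)$ be the largest interval on which the solution exists and satisfies
\begin{subequations}\label{eq:BA}
\begin{gather}
\cE(s)\leq C_1\eps\,s^{a+1},\label{eq:BAhigh}\\
s^{3/2}\|J\|_{L^2\cap L^\infty}+s\|\nabla J\|_{L^\infty}+s^{2-\delta}\|\dd w\|_{H^n}\leq C_2\eps .\label{eq:BAlow}
\end{gather}
\end{subequations}
For large $C_1,C_2$ we have $s^*>1$. Put
\[
\bar\eps=C_2\eps,\qquad\eps_*=C_1^\vartheta C_2^{1-\vartheta}\eps,
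\]
so that $\eps\leq\eps_*\leq\bar\eps$. Throughout this section $\bar\eps$ is small, and implicit constants do not depend on $C_1$ or $C_2$.

\begin{lemma}\label{lem:prelim}
On $[1,s^*)$ we have the pointwise bounds
\begin{equation}\label{eq:pt}
|w|\lesssim\bar\eps,\qquad|Zw|+|ZJ|\lesssim\bar\eps s^{-1},\qquad|\del J|\lesssim\bar\eps s^{-3/2},\qquad|\dd^2w|\lesssim\bar\eps s^{-2},
\end{equation}
and the estimates
\begin{equation}\label{eq:norms}
\|w\|_{N+1}\lesssim s^{1/2}\cE,\quad\|J\|_N\lesssim\cE,\quad\|O(J^2)\|_N\lesssim\bar\eps s^{-3/2}\cE,\quad\|\dd^2w\|_{N-1}\lesssim s^{-1}\cE .
\end{equation}
In particular \eqref{eq:coef} holds.
\end{lemma}

\begin{proof}
The pointwise bounds on $w$, $Zw$ and $ZJ$ follow from \eqref{eq:BAlow} and Sobolev embedding. The bound on $\dd^2w$ follows from \eqref{eq:solve}. The derivative $\del_sJ'$ is a linear function of $J$, with bounded coefficients depending only on $s$. Differentiating the first identity in \eqref{eq:solve} therefore gives
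\[
|\del_sJ|\lesssim|J|+s^{-1}|\nabla J|+\bar\eps|\del_sJ|,
\]
and we absorb the last term. This proves \eqref{eq:pt}. Since $P_1=O(J)$, it also proves \eqref{eq:coef}.

By definition $\|w\|_{N+1}\lesssim s\|\dd w\|_N\leq s^{1/2}\cE$. From \eqref{eq:solve} and \eqref{eq:moser},
\[
\|J\|_N\lesssim\|J'\|_{N+1}+\bar\eps s^{-3/2}\|(w,J)\|_N,
\]
and absorption gives $\|J\|_N\lesssim\cE$. The third estimate in \eqref{eq:norms} now follows from Lemma \ref{lem:prod}. Finally, by \eqref{eq:solve},
\[
\|\dd^2w\|_{N-1}\lesssim s^{\delta-1}\|\dd w\|_N+\bar\eps s^{-2}\|(w,J)\|_N+\bar\eps s^{-3/2}\cE\lesssim s^{-1}\cE .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:interp}
On $[1,s^*)$ we have
\begin{equation}\label{eq:mid}
s^{3/2}\|J\|_{H^{n+4}}+s\|w\|_{H^{n+4}}+s^2\|\dd w\|_{H^{n+4}}\lesssim\eps_*s^\nu,\qquad\|\dd^2w\|_{H^{n+3}}\lesssim\eps_*s^{-3+2\nu}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u=(s^{3/2}J,\,s^2\dd w)$. By \eqref{eq:BAlow}, $\|u\|_{L^2}\lesssim C_2\eps s^\delta$. Since $N\delta=1$, \eqref{eq:BAhigh} and \eqref{eq:norms} give
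\[
\|u\|_{H^N}\lesssim s\|u\|_N\lesssim C_1\eps s^{a+4}.
\]
Now $\|u\|_{H^{n+4}}\lesssim\|u\|_{L^2}^{1-\vartheta}\|u\|_{H^N}^\vartheta$, and $\delta+\vartheta(a+4)\leq\nu$ by the choice of $N$. This gives the first estimate. It follows that the coefficients in $O(\cdot)$ are uniformly bounded multipliers on $H^k$ for $k\leq n+4$. The second estimate then follows from \eqref{eq:solve}.
\end{proof}

\subsection{Lower-order bootstraps}

\subsubsection{Klein-Gordon component}

Suppose that $m>0$. Put $\psi=s^{3/2}\phi$ and $b=-g^{00}=1+O(h)$. On scalar functions, a prime will denote $\del_s$. Define
\[
\rho=b\psi'^2+m^2\psi^2,\qquad q=b\psi\psi' .
\]
By \eqref{eq:mid}, $\|(\psi,\psi')\|_{H^{n+4}}\lesssim\eps_*s^\nu$. We show that the particular combination $\rho$ does not grow at all.

\begin{proposition}\label{prop:KG}
Let $\mathcal X=L^1\cap H^{n+2}$. If $m>0$, then
\begin{equation}\label{eq:rho}
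\|\rho\|_{\mathcal X}\lesssim\eps_*^2,\qquad\big\|b\psi'^2-m^2\psi^2-q'\big\|_{\mathcal X}\lesssim\eps_*^2s^{-1+2\nu}.
\end{equation}
\end{proposition}

\begin{proof}
The scalar equation is $-g^{\alpha\beta}D_\alpha D_\beta\phi+m^2\phi=O(J^2)$. The components of the flat Hessian are
\[
(D^2\phi)_{00}=\phi'',\qquad(D^2\phi)_{0i}=s^{-1}\nabla_i\phi'-s^{-2}\nabla_i\phi,\qquad(D^2\phi)_{ij}=s^{-2}\nabla_i\nabla_j\phi-s^{-1}\delta_{ij}\phi' .
\]
Therefore
\begin{equation}\label{eq:ode}
b\psi''+\frac{n-3}s\,b\psi'+m^2\psi=e,\qquad
s^{-3/2}e=O(J^2)+s^{-1}O(h\,\nabla^{\leq1}\phi')+s^{-2}O(\nabla^{\leq2}\phi).
\end{equation}
By \eqref{eq:mid},
\[
\|e\|_{H^{n+2}}\lesssim\eps_*s^{-3/2+2\nu},\qquad\|b'\|_{H^{n+2}}\lesssim\eps_*s^{-2+\nu},\qquad\|q\|_{\mathcal X}\lesssim\eps_*^2s^{2\nu}.
\]
From \eqref{eq:ode} we compute
\begin{align*}
q'&=b\psi'^2-m^2\psi^2+b'\psi\psi'+\psi e-\tfrac{n-3}s\,q,\\
\rho'&=b'\psi'^2+2\psi'e-\tfrac{n-3}s\big(\rho+b\psi'^2-m^2\psi^2\big).
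\end{align*}
The first identity gives the second estimate in \eqref{eq:rho}. Inserting it into the second identity, we find that $\tilde\rho=\rho+\frac{n-3}sq$ satisfies
\[
\big\|\tilde\rho'+\tfrac{n-3}s\tilde\rho\big\|_{\mathcal X}\lesssim\eps_*^2s^{-3/2+3\nu}=\eps_*^2s^{-5/4}.
\]
As $n\geq3$, integration gives $\|\tilde\rho\|_{\mathcal X}\lesssim\eps_*^2$. The same bound follows for $\rho$.
\end{proof}

\begin{lemma}\label{lem:J}
There are constant vectors $j_0,j_1$, invariant under rotations of the frame and equal to zero if $m=0$, such that
\begin{equation}\label{eq:Jexp}
\big\|J-s^{-3/2}(\psi j_0+\psi'j_1)\big\|_{H^{n+2}}\lesssim\eps_*s^{-2+\nu}.
\end{equation}
Moreover $s^{3/2}\|J\|_{L^2\cap L^\infty}+s\|\nabla J\|_{L^\infty}\lesssim\eps_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:mid}, the components $\dd w$ and $\del^2w$ of $J$ are bounded by the right side of \eqref{eq:Jexp}. For $m=0$ there are no other components. For $m>0$ the same bound holds for every component carrying a factor $s^{-1}$. Up to errors of this size, the three remaining components are
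\[
m\phi=ms^{-3/2}\psi,\qquad\phi'\approx s^{-3/2}\psi',\qquad\phi''\approx-m^2s^{-3/2}\psi,
\]
the last by \eqref{eq:ode}. This proves \eqref{eq:Jexp}.

When $m>0$, the bound for $\rho$ in $L^1\cap L^\infty$ gives $\|(\psi,\psi')\|_{L^2\cap L^\infty}\lesssim\eps_*$. The estimate for $J$ follows in both cases. The estimate for $\nabla J$ is contained in \eqref{eq:mid}.
\end{proof}

\subsubsection{Wave component}

\begin{lemma}\label{lem:wlow}
We have $s^2\|\dd w\|_{H^n}\lesssim\eps_*\ell^{12}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gauge}, $H(h)=0$ and $E^{\mu\nu}=0$. Hence
\[
G'(h)=O(h\,\dd^2h)+O(J^2).
\]
In the last term, replace the coefficients by their values at $(w,J,s^{-1})=0$, and insert \eqref{eq:Jexp}. By \eqref{eq:mid} this gives
\[
s^3G'(h)=k_1\psi^2+k_2\psi'^2+k_3\psi\psi'+\mathcal R,\qquad\|\mathcal R\|_{H^{n+2}}\lesssim\eps_*^2s^{-1/2+2\nu}.
\]
Here the $k_i$ are constant rotation invariant tensors, and they vanish if $m=0$.

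For $m>0$ we have $2\psi\psi'=(\psi^2)'$. By \eqref{eq:rho} and \eqref{eq:mid}, both $2m^2\psi^2+q'$ and $2\psi'^2-q'$ are bounded in $H^{n+2}$ by $C\eps_*^2$. So
\[
s^3G'(h)=f_1+\del_sf_2,\qquad\|f_1\|_{H^{n+2}}+s^{-2\nu}\|f_2\|_{H^{n+2}}\lesssim\eps_*^2 .
\]
Since $\del_sf_2=\del_\tau(s^{-1}f_2)+s^{-1}f_2$, Proposition \ref{prop:decay} applies with $\mathcal D\lesssim\eps+\eps_*^2$.

If $m=0$ we must also estimate $\phi$. In that case $s^3\Box\phi=s^3\big(O(h\,\dd^2\phi)+O(J^2)\big)$ is bounded in $H^{n+2}$ by $C\eps_*^2$, and the same proposition applies.
\end{proof}

\subsection{Highest-order bootstraps}

Let $\bP$ be the operator of Proposition \ref{prop:energy} with the coefficients of our solution. Let $\bP_0$ be the same operator with $P_1$ replaced by zero. When $m>0$ we identify $w$ with $(h,0)$.

\begin{lemma}\label{lem:comm}
With $\alpha(s)=\bar\eps s^{-1}+s^{-1-\delta}$, we have
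\begin{align}
s^{-k\delta}\|\bP\Gamma_k\Phi\|_{L^2}&\lesssim\alpha\cE,&&k\leq N+1,\label{eq:top}\\
s^{1/2-k\delta}\|\bP_0\Gamma_kw\|_{L^2}&\lesssim\alpha\cE,&&k\leq N.\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
For $k=0$, both $\bP\Phi$ and $\bP_0w$ are $O(J^2)$, and \eqref{eq:norms} applies. Let $k\geq1$. One derivative of \eqref{eq:main} gives
\begin{equation}\label{eq:once}
\cP^{\alpha\beta}Z\del^2_{\alpha\beta}\Phi+m^2\Pi Z\Phi+s^{-1}c(h)Z\dd\Phi=O(Zw\,J)+O(J\,ZJ').
\end{equation}
We apply $Z^{k-1}$ and contract indices to form $s^{-k\delta}\Gamma_k$. There are three kinds of error term.

The first comes from the right side of \eqref{eq:once}. By Lemmas \ref{lem:prod} and \ref{lem:prelim},
\begin{align*}
\|O(Zw\,J)\|_N&\lesssim\|Zw\|_{L^\infty}\|J\|_N+\|J\|_{L^\infty}\|w\|_{N+1}\lesssim\bar\eps s^{-1}\cE+\bar\eps s^{-3/2}s^{1/2}\cE,\\
\|O(J\,ZJ')\|_N&\lesssim\|ZJ\|_{L^\infty}\|J\|_N+\|J\|_{L^\infty}\big(\|J'\|_{N+1}+\|w\|_N\big)\lesssim\bar\eps s^{-1}\cE .
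\end{align*}
The first line contains the below-critical term. It uses both the weight in $\cE$ and the sharp decay of $J$.

The second kind arises when a derivative falls on a coefficient $\mathsf c\in\{\cP,\,s^{-1}c(h)\}$ on the left side. These terms have the form
\[
Z^i(Z\mathsf c)\,Z^{j+1}J,\qquad i+j\leq N-1,\qquad Z\mathsf c=O(Zw)+O(ZJ).
\]
By \eqref{eq:moser}, $\|O(Zw)\|_N\lesssim s^{1/2}\cE$ and $\|O(ZJ)\|_{N-1}\lesssim\cE$. We apply \eqref{eq:GN} to the pair $(O(Zw),J)$ at order $N$, and to the pair $(O(ZJ),ZJ)$ at order $N-1$. The result is at most a constant times
\[
\|Zw\|_{L^\infty}\cE+\|J\|_{L^\infty}s^{1/2}\cE+\|ZJ\|_{L^\infty}\cE\lesssim\bar\eps s^{-1}\cE .
\]

The third kind arises from commuting $\Gamma_k$ with $\del^2$ and $s^{-1}\dd$. Since $\gamma$ has constant curvature, these terms are pointwise bounded by
\[
Cs^{-k\delta}s^{-1}\sum_{j<k}|\nabla^j\dd\Phi| .
\]
Their $L^2$ norm is $\lesssim s^{-1-\delta}\cE$. This proves \eqref{eq:top}.

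For \eqref{eq:second}, apply $s^{-k\delta}\Gamma_k$ directly to \eqref{eq:wave}. The coefficients on its left side depend only on $h$. The same three kinds of term, together with Lemma \ref{lem:prelim}, give
\begin{align*}
s^{-k\delta}\|\bP_0\Gamma_kw\|_{L^2}&\lesssim\|O(J^2)\|_N+\|Zh\|_{L^\infty}\|\dd^2w\|_{N-1}+\|h\|_N\|\dd^2w\|_{L^\infty}+s^{-1-\delta}\|\dd w\|_N\\
&\lesssim\big(\bar\eps s^{-3/2}+s^{-3/2-\delta}\big)\cE .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:high}
If $\bar\eps$ is small enough, then $\cE(s)\lesssim\eps s^{a+1}$.
\end{lemma}

\begin{proof}
The commutator $[\Gamma_k,\nabla]$ has order at most $k-1$, so \eqref{eq:ell} gives
\[
\cE\simeq\sum_{k\leq N+1}s^{-k\delta}\|\Gamma_k\Phi\|_E+s^{1/2}\sum_{k\leq N}s^{-k\delta}\|\Gamma_kw\|_E .
\]
Each $\Gamma_k\Phi$ and $\Gamma_kw$ is a section of $\cV$ or of $T^*\HH^n\otimes\cV$. Hence Proposition \ref{prop:energy} applies to all of them with the same exponent $a$. The weights $s^{-k\delta}$ are nonincreasing, so Lemma \ref{lem:comm} yields
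\[
s^{-a-1/2}\cE(s)\lesssim\eps+\int_1^s\alpha(\sigma)\,\sigma^{-a-1/2}\cE(\sigma)\,d\sigma .
\]
By Gr\"onwall's inequality, $\cE(s)\lesssim\eps s^{a+1/2+C\bar\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
First choose $C_1$ so large that Lemma \ref{lem:high} improves \eqref{eq:BAhigh} by a factor $2$. Since $\ell^{12}\lesssim s^\delta$, Lemmas \ref{lem:J} and \ref{lem:wlow} bound the left side of \eqref{eq:BAlow} by $CC_1^\vartheta C_2^{1-\vartheta}\eps$. Next choose $C_2$ so large that this is at most $\frac12C_2\eps$. Finally choose $\eps_0$ so that $C_2\eps_0$ meets all the smallness requirements above.

If $s^*$ were finite, the local theory would continue the solution, and with it \eqref{eq:BA}, beyond $s^*$. Hence $s^*=\infty$. By Lemma \ref{lem:gauge} the solution satisfies \eqref{eq:field}. The estimates \eqref{eq:decay} follow from Lemmas \ref{lem:J} and \ref{lem:wlow}, the second identity in \eqref{eq:solve}, and the embedding $H^n\subset C^1$.

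Let $c$ be an affinely parametrised future-directed causal geodesic. As $h$ is small, $\dot s>0$ and $|\dot c|\lesssim\dot s$. Since $D^2s=-s\gamma\leq0$,
\[
\ddot s=\Hess_gs(\dot c,\dot c)\leq C|Dh|\,\dot s^2\leq Cs^{-3/2}\dot s^2 .
\]
So $\dot s$ is bounded. On a bounded parameter interval, $(c,\dot c)$ therefore stays in a compact set, and the geodesic extends.
\end{proof}

\section{Asymptotically flat data}\label{sec:flat}

\subsection{Reduction to a hyperboloid}

As in Friedrich's approach to the vacuum equations \cite{Friedrich}, we evolve the data for a finite time and then use the stationary exterior to complete a hyperboloid.

\begin{proof}[Proof of Theorem \ref{thm2}]
A change of length scale preserves admissibility, so we may take $R=1/8$. We place the data at $t=1/2$. Let $\chi(r)$ be a cutoff equal to $0$ for $r\leq R/2$ and to $1$ for $r\geq3R/4$. We extend $\Phi_e=(g_e-\eta,\phi_e)$ to all $r$ by multiplying $M$, $g_e-g_M$ and $\phi_e$ by $\chi$. From now on $f=1-2M\chi r^{2-n}$.

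\emph{Step 1: a finite slab.} We use \eqref{eq:red} with $T=\del_t$. We omit the last term of \eqref{eq:H}, and apply $H$ to $g-g_e$ instead of $h$. We take the initial lapse and shift from $g_e$, and choose $\del_tg_{0\mu}$ as in Lemma \ref{lem:gauge}.

The Cauchy data of $\Phi-\Phi_e$ and the source $E(\Phi_e)$ have size $\lesssim\eps$ and are supported in $\{r\leq1/8\}$. For $N_1$ large, Section \ref{sec:local} gives a smooth solution on $\{|t-\frac12|\leq\frac92\}$ with $\|\Phi\|_{C^{N_0+2}}\lesssim\eps$. The argument of Lemma \ref{lem:gauge} shows that it solves \eqref{eq:field}. By finite speed of propagation, $\Phi=\Phi_e$ where $0.99(r-\frac18)>|t-\frac12|$. In particular
\begin{equation}\label{eq:ext}
\Phi=\Phi_e\qquad\text{on }\{\tfrac12\leq t\leq5,\ r\geq t-\tfrac14\}.
\end{equation}

\emph{Step 2: the hyperboloid.} Let
\[
\mathcal H=\{t=t_*(r)\},\qquad t_*(r)=1+\int_0^r\frac{\sigma\,d\sigma}{f(\sigma)\sqrt{f(\sigma)+\sigma^2}} .
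\]
For $r\leq3$, the function $t_*$ is $C\eps$-close to $\sqrt{1+r^2}$, together with any fixed number of derivatives. So $t_*<5$ there, and $t_*<r+\frac14$ for $2\leq r\leq3$. By \eqref{eq:ext} we obtain a smooth solution on
\[
\mathscr M_1=\{\tfrac12\leq t\leq t_*(r)\}
\]
by using $\Phi$ for $r\leq3$ and $\Phi_e$ for $r\geq2$.

Identify $\mathcal H$ with $\HH^n$, where $\gamma=(1+r^2)^{-1}dr^2+r^2d\Omega^2$. For the metric $g_M$, the unit normal and the induced metric of $\mathcal H$ are
\[
f^{-1}\sqrt{f+r^2}\,\del_t+r\del_r\qquad\text{and}\qquad(f+r^2)^{-1}dr^2+r^2d\Omega^2 .
\]
The angular principal curvatures equal $1$, and the normal has divergence $n$. So the second fundamental form equals the induced metric. Both differ from $\gamma$ by at most $C\eps r^{-n}$, together with their covariant derivatives.

Unit normal and tangent vectors of $\mathcal H$ have Cartesian components of size at most $Cr$. Each derivative of $g_e-g_M$ or $\phi_e$ gains a factor $r^{-1}$. These two fields therefore change the data on $\{r\geq2\}$, and the covariant derivatives appearing in \eqref{eq:small}, by at most $C\eps r^{1-n}$. The volume element of $\gamma$ is comparable to $r^{n-2}dr\,d\Omega$ there. Hence the data on $\mathcal H$ satisfy \eqref{eq:small} with $C\eps$ in place of $\eps$. Theorem \ref{thm1} gives a future complete solution $\mathscr M_2$ with these data.

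\emph{Step 3: gluing.} Take Gaussian coordinates on a collar of $\mathcal H$ in $\mathscr M_1$, with $s=1$ on $\mathcal H$. For $j\geq2$, consider a change of coordinates by $(s-1)^jY/j!$, where $Y$ is a vector field along $\mathcal H$. It changes $\del_s^{j-2}H(h)$ on $\mathcal H$ by $-3g(Y,\cdot)$, and leaves the lower derivatives unchanged. By induction and Borel's lemma, we can make $H(h)$ vanish to infinite order on $\mathcal H$.

The two solutions then satisfy \eqref{eq:red} to infinite order on $\mathcal H$, with the same Cauchy data. For both of them $\del_s^2\Phi$ is the small root of \eqref{eq:main}. To see this on $\mathscr M_1$, note that $\del_s^2\Phi$ is determined by the data, $\Rm_g$, $\Hess_g\phi$ and the equation $\del_sH=0$. The Schwarzschild curvature is invariant under radial boosts, so the counting in Step 2 bounds the frame components of $\Rm_g$ and $\Hess_g\phi$ by $C\eps$. Since $\cP^{00}$ is invertible, all higher derivatives of the two solutions also agree. Thus $\mathscr M_1\cup\mathscr M_2$ is a smooth solution.

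\emph{Step 4: causality.} The functions $t$ on $\mathscr M_1$ and $s$ on $\mathscr M_2$ are time functions, and causal curves have bounded coordinate speed with respect to them. Since $\mathcal H$ is spacelike, every past-inextendible causal curve reaches $\{t=\frac12\}$.

A future-directed causal geodesic that enters $\mathscr M_2$ is complete. Along an inextendible one that stays in $\mathscr M_1$ we have $t\to\infty$. Then $r\to\infty$, because $t\leq t_*(r)$. The geodesic thus eventually lies in the stationary end. There the conserved quantity $-g_e(\dot c,\del_t)$ is comparable to $\dot t$, so the geodesic is again complete. Steps 2 to 4 apply equally to the past half of the slab, and the theorem follows.
\end{proof}

\subsection{Existence of data}

The following proposition is not needed for either theorem. It shows that the hypotheses of Theorem \ref{thm2} can be met in every admissible theory. Part (ii) adapts Corvino's gluing \cite{Corvino}, using solution operators as in \cite{MOT}. Here \emph{even} means invariant under $x\mapsto-x$.

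\begin{proposition}\label{prop:data}
Fix an admissible theory, $R>0$ and $k\geq1$.
\begin{itemize}
\item[(i)] For every small $M$ there is a static, spherically symmetric end of order $k$ and size $\lesssim|M|$ with mass parameter $M$.
\item[(ii)] Let the function $\varphi$ and the symmetric tensor $u$ be smooth, even and compactly supported in $\{r<R\}$, with $\del_i\del_ju_{ij}=0$. Then there is a curve of initial data sets as in Theorem \ref{thm2}, starting at the trivial data, with tangent $\big(u_{ij}-\frac{u_{ll}}{n-1}\delta_{ij},\,0,\,\varphi,\,0\big)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We look for radial functions $v_1,v_2,\phi$, with
\[
g=-e^{2v_2}f\,dt^2+e^{2v_1}f^{-1}dr^2+r^2d\Omega^2,\qquad f=1-2Mr^{2-n}.
\]
By symmetry and \eqref{eq:noether}, it suffices to solve $E^t{}_t=E^r{}_r=E_\phi=0$. Let $C^k_p$ be the space of functions on $[R/2,\infty)$ with $r^p(r\del_r)^jv$ bounded for $j\leq k$. Take
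\[
v_1\in C^{k+1}_{2n-2},\qquad v_2,\phi\in C^{k+2}_{2n-2},\qquad m\phi\in C^k_{2n}.
\]
The orthonormal components of $\mathcal J$ lie in $C^k_n$. By Section \ref{sec:var}, $E^r{}_r$ involves neither the radial sectional curvatures nor $(\Hess_g\phi)_{rr}$. The other components of $\mathcal J$ lie in $C^{k+1}_n$. By (A2), $(E^t{}_t,E^r{}_r,E_\phi)$ is therefore a smooth function of $(M,v_1,v_2,\phi)$ with values in $C^k_{2n}\times C^{k+1}_{2n}\times C^k_{2n}$.

Up to constant factors, its derivative at the origin is
\[
\Big(r^{1-n}\del_r(r^{n-2}v_1),\quad r^{-2}\big(r\del_rv_2-(n-2)v_1\big),\quad(\Delta_{\RR^n}-m^2)\phi\Big).
\]
This has a bounded right inverse. For the first two entries, and for the third when $m=0$, integrate from infinity. When $m>0$, extend the source to $\RR^n$ and convolve with the exponentially decaying fundamental solution. The two highest derivatives are then read off from the radial equation.

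The implicit function theorem gives a solution of norm $\lesssim M^2$, depending smoothly on $M$. It is an end because $2n-2\geq n+1$. It is smooth because, after differentiating the second equation, we can solve the system for $\del_rv_1$, $\del_r^2v_2$ and $\del_r^2\phi$.

(ii) Take $\kappa=0$ and $\phi_1=0$. The momentum constraint holds by time reflection. Extend the ends from (i) with the cutoff $\chi$. Add $v_{ij}-\frac{v_{ll}}{n-1}\delta_{ij}$ to the induced metric and $\lambda\varphi$ to the scalar field, where $v$ is even and supported in $B=\{r\leq R\}$. The Hamiltonian constraint is then an even function supported in $B$. Its linear part in $(M,v,\lambda)$ is
\[
MF_0+\tfrac12\del_i\del_jv_{ij},
\]
where $\int F_0\neq0$ by the flux formula for the mass.

Bogovski\u\i's right inverse of the divergence preserves support in $B$ and is a pseudodifferential operator of order $-1$ \cite{CM}. Applying it twice and symmetrising gives an operator $\mathcal B$ of order $-2$, which preserves evenness and support in $B$. It satisfies $\frac12\del_i\del_j(\mathcal BF)_{ij}=F$ whenever $F$ is even with zero mean.

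For even $F$ supported in $B$, put
\[
M=\frac{\int F}{\int F_0},\qquad v=\lambda u+\mathcal B(F-MF_0).
\]
The constraint becomes $F=\mathcal N(\lambda,F)$, with $\mathcal N$ vanishing to second order at the origin. Fix a large $j$, and take the order of the ends larger still. Contraction in $H^j$ gives a solution with $\|F\|_{H^j}\lesssim\lambda^2$. Each further derivative of $F$ solves a linear equation whose operator is the identity plus one fixed small operator on $L^2$. Difference quotients and induction then show that $F$ is smooth.
\end{proof}

\end{document}
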